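\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\var}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Uniqueness and non-uniqueness for singular quasi-linear\\ parabolic equations with measures as initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
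\maketitle

\begin{abstract}
We consider parabolic equations of $p$-Laplace type with measurable coefficients in the whole singular range $1<p<2$. We prove that a nonnegative solution is determined by its initial trace whenever the trace gives no mass to sets of Hausdorff dimension at most $n-\frac{p}{2-p}$, and we show by an example that at this dimension uniqueness can fail. In particular, Widder's uniqueness theorem holds for all equations of the class if and only if $p>\frac{2n}{n+1}$.
\end{abstract}

\section{Introduction and main results}

This paper asks whether a measure determines the solution of a singular parabolic equation. Liskevich and Skrypnik \cite{LS}, extending the elliptic estimates of Kilpel\"ainen and Mal\'y \cite{KM}, showed that the measure controls the size of the solution when $\frac{2n}{n+1}<p<2$, and raised the question of smaller $p$. The same lower bound on $p$ appears in the Harnack inequality \cite{DGV} and in the recent Wiener criterion \cite{AP}. We find that it is the exact threshold for uniqueness, and we identify what remains true below it.

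Nonnegative solutions are determined by their initial traces for the heat equation \cite{W}, and there are results of this kind for the porous medium and fast diffusion equations \cite{Pi,DK}. For the $p$-Laplace equation with $1<p<2$, DiBenedetto and Herrero \cite{DH} studied initial traces, obtained existence for measure data when $p>\frac{2n}{n+1}$, and proved uniqueness for data attained in $L^1_{\rm loc}$. Existence for general equations with measures was developed in \cite{BG,Pe}, and uniqueness is recorded as open in \cite{BN}. The elliptic uniqueness problem has just been solved, by De~Filippis, Kuusi and Mingione \cite{DKM} for asymptotically homogeneous operators with $p>2$, and in \cite{U} for the $p$-Laplacian. Our main interest is the subcritical range $1<p\le\frac{2n}{n+1}$, where there is no fundamental solution and the intrinsic Harnack inequality fails.

Let $n\ge2$ and $1<p<2$. We study the equation
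\begin{equation}\label{eq}
u_t-\dv\A(x,t,\n u)=0\quad\text{in }\R^n\times(0,T).
\end{equation}
Here $\A$ is measurable in $(x,t)$, $\A(x,t,0)=0$, and for $\xi\ne\eta$
\begin{align}
\label{s1}(\A(x,t,\xi)-\A(x,t,\eta))\cdot(\xi-\eta)&\ge c_1(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\\
\label{s2}|\A(x,t,\xi)-\A(x,t,\eta)|&\le c_2(|\xi|+|\eta|)^{p-2}|\xi-\eta|,
\end{align}
where $c_1,c_2>0$. The prototype is $u_t=\Delta_pu$. We call $n,p,c_1,c_2$ the data, and write $\g$ for constants that depend only on them, unless further dependence is indicated.

By a \emph{solution} we mean a locally bounded function
\[
u\in C((0,T);L^2_{\rm loc}(\R^n))\cap L^p_{\rm loc}(0,T;W^{1,p}_{\rm loc}(\R^n))
\]
which satisfies \eqref{eq} in distributions and for which $\limsup_{t\to0}\int_B|u(x,t)|\,dx<\infty$ on every ball $B$. Nothing is assumed as $|x|\to\infty$. By Lemma~\ref{kato} below, there are Radon measures $\mu$ and $\mu^*$, the \emph{trace} and the \emph{absolute trace} of $u$, such that
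\[
u(t)\to\mu,\qquad |u(t)|\to\mu^*\qquad\text{as }t\to0.
\]
Convergence of measures is always tested on $C_c(\R^n)$. For $u\ge0$ the two traces coincide.

The results are governed by the number
\[
d_*=n-\frac p{2-p},
\]
which is negative exactly when $p>\frac{2n}{n+1}$.

\begin{theorem}\label{T1}
Let $1<p<2$, and let $u,v$ be solutions to \eqref{eq} with traces $\mu,\nu$. Then
\[
|u(t)-v(t)|\to|\mu-\nu|+2\sigma\quad\text{as }t\to0,
\]
where the measure $\sigma\ge0$ is concentrated on a Borel set of Hausdorff dimension at most $d_*$, and $\sigma=0$ if $d_*<0$. If $\sigma=0$ and $\mu\le\nu$, then $u\le v$.
\end{theorem}

\begin{theorem}\label{T2}
Let $1<p\le\frac{2n}{n+1}$. There are $T>0$, a vector field $\A$ satisfying \eqref{s1}, \eqref{s2}, and a probability measure $\mu$ on a compact set of Hausdorff dimension $d_*$, with $\mu(B_r(x))\le\g r^{d_*}$ for all balls, such that \eqref{eq} has a continuum of distinct positive continuous solutions with trace $\mu$.
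\end{theorem}

In Theorem~\ref{T1} we always have $\sigma\le\mu^*+\nu^*$. For nonnegative solutions $\sigma\le\mu$, because $(u-v)_+\le u$. This gives the following statement.

\begin{corollary}\label{cor}
Let $u,v$ be solutions with traces $\mu\le\nu$. Then $u\le v$ in each of the following cases:
\begin{enumerate}
\item[(i)] $p>\frac{2n}{n+1}$;
\item[(ii)] $u,v\ge0$, and $\mu$ vanishes on Borel sets of dimension at most $d_*$;
\item[(iii)] both $\mu^*$ and $\nu^*$ vanish on such sets.
\end{enumerate}
Nonnegative solutions of all equations \eqref{eq}--\eqref{s2} are determined by their traces if and only if $p>\frac{2n}{n+1}$.
\end{corollary}

For Theorem~\ref{T1} we show that mass of $\sigma$ in dimension above $d_*$ makes $u-v$ take both signs on large parts of many intrinsic cylinders. Across $N$ dyadic levels of $u-v$ this costs logarithmic energy of order $N^2$, while the equation allows only order $N$. Cutting off by the joint size of two solutions, and working at record radii of the measure, are devices also used in \cite{DKM}. The way we count these radii is close to Pliss' lemma \cite{Pl}. No homogeneity of $\A$ and no Harnack inequality is needed.

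\begin{remark}
1. The solutions of Theorem~\ref{T2}, extended by zero to $t<0$, solve $u_t-\dv\A=\mu\otimes\delta_{t=0}$. Each is the limit, as $s\to0$, of the solutions started at time $s$ from its own bounded positive values $u(s)\to\mu$. So approximation of the data does not select a solution.

2. The field in Theorem~\ref{T2} is the $\xi$-gradient of a convex function, but it depends on $t$ and is not homogeneous. For the prototype, Corollary~\ref{cor} applies, while the case of traces charging sets of dimension $d_*\ge0$ is left open.
\end{remark}

Section~2 collects integral estimates for a pair of solutions. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~3 and~4. In Section~5 we apply the results to obtain unique solvability of the Cauchy problem for Morrey measures.

\section{Integral estimates of solutions}

For two solutions $u,v$ (one of which may be zero) put
\[
w=u-v,\quad S=(u^2+v^2)^{1/2},\quad D=|\n u|+|\n v|,\quad X=\A(\n u)-\A(\n v),\quad \E=X\cdot\n w,
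\]
omitting the arguments $(x,t)$ of $\A$. Since $|\n w|\le D$, conditions \eqref{s1}, \eqref{s2} give
\begin{equation}\label{alg}
D^{p-2}|\n w|^2\le\g\E,\qquad |X|^{\frac p{p-1}}\le\g\E .
\end{equation}
Let $\Psi\in C^2(\R^2)$, let $\var(x)$ be Lipschitz with compact support, and let $0<s<t<T$. Steklov averaging yields
\begin{equation}\label{chain2}
\int\Psi(u,v)\var\,dx\Big|_s^t+\int_s^t\!\!\int\big[\A(\n u)\cdot\n(\Psi_u\var)+\A(\n v)\cdot\n(\Psi_v\var)\big]=0 .
\end{equation}
For $\Psi=\Phi(w)$ this reads
\begin{equation}\label{chain}
\int\Phi(w)\var\,dx\Big|_s^t+\int_s^t\!\!\int\Phi''(w)\E\var=-\int_s^t\!\!\int\Phi'(w)X\cdot\n\var .
\end{equation}
By \eqref{alg} and Young's inequality, for $\xi\ge0$, $q\ge p$, and wherever $\Phi''>0$,
\begin{equation}\label{young}
|\Phi'X\cdot\n\xi^q|\le\tfrac12\Phi''\E\xi^q+\g(q)|\Phi'|^p(\Phi'')^{1-p}\xi^{q-p}|\n\xi|^p .
\end{equation}

Let $\theta$ be the even $C^2$ function with $\theta''(z)=\frac12(2-|z|)_+$ and $\theta(z)=|z|$ for $|z|\ge2$. Put $\theta_h(z)=h\theta(z/h)$. Then $0\le\theta_h(z)-|z|\le h$, $\theta''\ge\frac12$ on $[-1,1]$, and
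\begin{equation}\label{theta}
|\theta'(z)-\sgn z|\le\theta''(z)\le1\qquad(z\ne0).
\end{equation}

The first two lemmas are variants of the local $L^1$ estimates of \cite{HP,DH}. Their proofs use the equation only on the support of the cut-off functions.

\begin{lemma}\label{tail}
Let $m\ge3$, $q=\frac{mp}{2-p}$ and $\eps>0$. For every compactly supported Lipschitz $\xi\ge0$ and all $K>0$, $t\in(0,T)$,
\[
\int_{\{w(t)>K\}}w(t)\,\xi^q\,dx\le(1+\eps)\limsup_{s\to0}\int w_+(s)\,\xi^q\,dx+\g(m,\eps)\,t^{q/p}K^{1-m}\int|\n\xi|^q\,dx .
\]
\end{lemma}

\proof Put $\alpha=\frac{2-p}2$ and $\varkappa=\frac{2-p}m=\frac pq$. Let $\Phi$ vanish for $z\le0$, with $\Phi''(z)=cz^{m-2}(1+z)^{1-m-\alpha}$ for $z>0$ and $c$ chosen so that $\Phi'(\infty)=1$. Then $\Phi(z)\le z_+$ and $\Phi(z)/z\to1$ as $z\to\infty$. The function $(\Phi')^p(\Phi'')^{1-p}$ is comparable to $z^{m+p-2}$ on $(0,1)$ and to $z^{(1+\alpha)(p-1)}$ on $(1,\infty)$. As $(1+\alpha)(p-1)\le1-\varkappa$, it is at most $\g(m)\Phi^{1-\varkappa}$.

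By \eqref{chain}, \eqref{young} and H\"older's inequality, $y(t)=\int k\Phi(w/k)\xi^qdx$ satisfies
\[
y'\le\g(m)\,k^{p-2+\varkappa}\,y^{1-\varkappa}\Big(\int|\n\xi|^q\Big)^\varkappa .
\]
Integrating, we get $y(t)^\varkappa\le y(s)^\varkappa+\g(m)\big(t^{q/p}k^{1-m}\int|\n\xi|^q\big)^\varkappa$. It remains to raise this to the power $1/\varkappa$ and take $k=K/L$, with $L=L(m,\eps)$ so large that $\Phi(z)/z$ is close to $1$ for $z\ge L$. \qed

\begin{lemma}\label{energy}
Let $\limsup_{s\to0}\int_{B_{4R}}|u(s)|\,dx\le M$. For $t<\min\{1,T\}$ and $k>0$,
\[
\int_{B_{3R}}|u(t)|\,dx\le C,\qquad\int_0^t\!\!\int_{B_{2R}}|\n u|^{p-1}\le Ct^{1/p},\qquad\int_0^t\!\!\int_{B_R\cap\{|u|<k\}}|\n u|^p\le Ck,
\]
where $C$ depends only on the data, $R$ and $M$.
\end{lemma}

\proof The first bound is Lemma~\ref{tail} with $K=1$, for the pairs $(u,0)$ and $(0,u)$. Next use \eqref{chain} and \eqref{young} with $v=0$, $\Phi''(z)=(1+|z|)^{-1-\alpha}$ and $\Phi(0)=\Phi'(0)=0$. Since $\Phi'$ is bounded and $(1+\alpha)(p-1)\le1$, we obtain $\int_0^t\int_{B_{2R}}(1+|u|)^{-1-\alpha}|\n u|^p\le C$. Hence
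\[
\int_0^t\!\!\int_{B_{2R}}|\n u|^{p-1}\le C\Big(\int_0^t\!\!\int_{B_{2R}}(1+|u|)^{(1+\alpha)(p-1)}\Big)^{1/p}\le Ct^{1/p}.
\]
The last bound now follows from \eqref{chain} with $\Phi=\theta_k-\theta_k(0)$, for which $0\le\Phi(z)\le|z|$ and $|\Phi'|\le1$. \qed

\begin{lemma}\label{kato}
The distribution $\lambda[u,v]=\dv(X\sgn w)-\partial_t|w|$ is a nonnegative measure, finite on $B\times(0,t)$ for every ball $B$ and $t<T$. As $t\to0$, the functions $w_\pm(t)$ converge to Radon measures $\sigma_\pm$, and
\begin{equation}\label{mass}
\Big|\int w_\pm(t)\var\,dx-\int\var\,d\sigma_\pm+\frac12\int_{\R^n\times(0,t)}\var\,d\lambda[u,v]\Big|\le\int_0^t\!\!\int|X||\n\var| .
\end{equation}
Moreover, for $0<h\le1$ and $t\le1$, $t<T$,
\begin{equation}\label{low}
\int_0^t\!\!\int_{B_2\cap\{|u|<h\}}|\n u|^p\le\g h^p+\g h\,\lambda[u,0](B_4\times(0,t)).
\end{equation}
\end{lemma}

\proof By \eqref{chain}, $\lambda[u,v]$ is the distributional limit of $\theta_\delta''(w)\E\ge0$ as $\delta\to0$. Since $w$ is continuous in time,
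\begin{equation}\label{abs}
\int|w|\var\,dx\Big|_s^t=-\int_s^t\!\!\int\sgn(w)X\cdot\n\var-\int_{\R^n\times(s,t)}\var\,d\lambda[u,v].
\end{equation}
By Lemma~\ref{energy}, $X$ is locally integrable up to $t=0$. So we may let $s\to0$ in \eqref{abs} and in the equation for $w$. This proves all assertions up to \eqref{mass}.

For \eqref{low}, take $v=0$ and $\var=\xi^p$, where $\xi=1$ on $B_2$ and $\xi$ is supported in $B_4$. Subtract \eqref{abs} from \eqref{chain} with $\Phi=\theta_h$. Using \eqref{theta} we find
\[
\frac1h\iint\theta''(u/h)|\n u|^p\xi^p\le\g h+\g\lambda[u,0](B_4\times(0,t))+\g\iint\theta''(u/h)|\n u|^{p-1}\xi^{p-1},
\]
and Young's inequality finishes the proof. \qed

\medskip
The next estimate supplies the upper bound for the logarithmic energy.

\begin{lemma}\label{upper}
For each $R$ there are a constant $C$ and a function $\omega(t)$ tending to $0$ as $t\to0$, both depending on $u,v$ and $R$, such that
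\[
\int_0^t\!\!\int_{B_R\cap\{S>k,\ |w|<h\}}\E\le C\,\frac{h^2}k+h\,\omega(t)
\]
whenever $0<h\le2k$ and $t<\min\{1,T\}$.
\end{lemma}

\proof Let $\zeta=\zeta_0(S/k)$, where $\zeta_0$ is smooth and nondecreasing, $\zeta_0=0$ on $[0,\frac12]$ and $\zeta_0=1$ on $[1,\infty)$. Fix a cut-off function $\var\ge0$ equal to $1$ on $B_R$. For $0<\delta\le h/2$ apply \eqref{chain2} to
\[
\Psi=\zeta^2\theta_h(w)+(1-\zeta^2)\theta_\delta(w).
\]
The first derivatives of $\Psi$ are bounded by $\g$. Also $|\theta_h-\theta_\delta|\le h$, and $|\theta_h'(w)-\theta_\delta'(w)|\le4\theta''(w/h)$ by \eqref{theta}. The derivatives of $\zeta$ vanish for $S\ge k$. Therefore
\begin{align*}
\A(\n u)\cdot\n\Psi_u+\A(\n v)\cdot\n\Psi_v
&\ge\frac{\zeta^2}h\theta''(w/h)\E-\g\Big(\frac\zeta k\theta''(w/h)D^{p-1}|\n w|+\frac h{k^2}D^p\Big)\mathbf 1_{\{S<k\}}\\
&\ge\frac{\zeta^2}{2h}\theta''(w/h)\E-\g\frac h{k^2}D^p\mathbf 1_{\{S<k\}},
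\end{align*}
because $D^{p-1}|\n w|\le\g\E^{1/2}D^{p/2}$. By Lemma~\ref{energy}, the last term contributes at most $Ch/k$ to the integral.

Further, $0\le\Psi-|w|\le h\zeta^2+\delta\le2hS/k+\delta$. We conclude that
\[
\frac1{4h}\int_s^t\!\!\int_{\{S>k,\ |w|<h\}}\E\var\le C\frac hk+C\delta-\int|w|\var\,dx\Big|_s^t+\g\int_0^t\!\!\int D^{p-1}|\n\var| .
\]
Let $\delta\to0$ and $s\to0$. By \eqref{abs}, the lemma holds with
\[
\omega(t)=\g\int_{\R^n\times(0,t)}\var\,d\lambda[u,v]+\g\int_0^t\!\!\int D^{p-1}|\n\var|.\qquad\qed
\]

\section{Proof of Theorem~\ref{T1}}

Set
\[
\m=\mu^*+\nu^*,\qquad\sigma=\min\{\sigma_+,\sigma_-\},\qquad\lambda=\lambda[u,v]+\lambda[u,0]+\lambda[v,0].
\]
Then $\sigma_\pm\le\m$ and $\sigma_+-\sigma_-=\mu-\nu$, so that $|w(t)|\to|\mu-\nu|+2\sigma$.

If $\sigma=0$ and $\mu\le\nu$, then $\sigma_+=0$. Lemma~\ref{tail} then gives $\int_{B_R\cap\{w>K\}}w(t)\,dx\le\g(m) t^{q/p}K^{1-m}R^{n-q}$. Taking $q>n$ and letting $R\to\infty$, we get $w\le K$ for every $K>0$. Thus only the assertion about the dimension needs proof.

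\subsection{Main lemma}

Fix $d\in(d_*,n]$. Choose $b>\frac p{2-p}$ so close to $\frac p{2-p}$ that
\[
\beta:=\frac{p(d+b)}{nb}-(2-p)>0 .
\]
This is possible since $d+\frac p{2-p}>n$. Then choose $m\ge3$ with $b(m-1)>q=\frac{mp}{2-p}$. In this subsection all constants depend only on the data, $d$ and $M$.

\begin{lemma}\label{level}
There are $k_0$ and $C$ with the following property. If $k\ge k_0$, $\rho=k^{-1/b}$ and $\mu^*(B_{4\rho}(x))\le M\rho^d$, then for almost all $t<\min\{1,T\}$
\[
|B_{2\rho}(x)\cap\{|u(t)|>k\}|\le Ck^{-2-\beta}\int_{B_{2\rho}(x)\cap\{k/2<|u(t)|<k\}}|\n u(t)|^p\,dx .
\]
\end{lemma}

\proof Let $V=|B_{2\rho}(x)\cap\{|u(t)|>k/2\}|$. Lemma~\ref{tail} gives $kV\le C\rho^d+Ck^{1-m}\rho^{n-q}\le C\rho^d$. Thus $V\le C\rho^{d+b}$, which is at most $\frac12|B_{2\rho}|$ for large $k$. The Sobolev--Poincar\'e inequality, applied to $f=\min\{(|u|-k/2)_+,k/2\}$ on $B_{2\rho}(x)$, yields $\int f^p\le\g V^{p/n}\int|\n f|^p$. Finally, $V^{p/n}\le Ck^{p-2-\beta}$. \qed

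\begin{lemma}\label{main}
Let $T>1$ and $\m(B_9)\le M$. Let $E\subset\overline{B_1}$ be a compact set such that
\[
\sigma(E)\ge1,\qquad\m(B_\rho(x))\le M\rho^d\quad\text{for }x\in E,\ 0<\rho\le1 .
\]
There are $\kappa\in(0,1)$ and $C$ such that, if $\lambda(B_4\times(0,1))\le\kappa$, then for all integers $N\ge1$
\[
\int_\kappa^1\!\!\int_{B_2\cap\{S>\kappa,\ 2^{-N}\kappa<w<\kappa\}}\frac{\E}{w^2}\ge\frac{N^2}C .
\]
\end{lemma}

\proof \emph{Step 1: $w$ takes both signs on large sets.} Let $0\le\xi\le1$ be a cut-off function supported in $B_2$ and equal to $1$ on $\overline{B_1}$. Put $\delta(x)=\dist(x,E)$. For large $K$ we split the set $B_2\cap\{w(t)>K\}$ into
\[
H_1(t)=B_2\cap\{w(t)>\max(K,\delta^{-b})\},\qquad H_2(t)=B_2\cap\{K<w(t)\le\delta^{-b}\}.
\]

Choose functions $g_i\ge0$ supported in $[2^{-i-1},2^{-i+1}]$, with $|g_i'|\le C2^i$ and $\sum_{i\in\mathbb Z}g_i^q=1$ on $(0,\infty)$. Apply Lemma~\ref{tail} to $\xi g_i(\delta)$ at the level $K_i=\max\{K,2^{(i-1)b}\}$, and sum over $i$. For $t<1$ we get
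\begin{equation}\label{H1}
\int_{H_1(t)}w\,\xi^q\,dx\le(1+\eps)\int_{\R^n\setminus E}\xi^q\,d\sigma_++C(\eps)\sum_{i\ge-2}K_i^{1-m}2^{iq}.
\end{equation}
Since $b(m-1)>q$, the series tends to $0$ as $K\to\infty$.

Now let $k=2^{l-1}K$, $l=0,1,\dots$, and $\rho=k^{-1/b}$. At points of $H_2(t)$ where $2k<w\le4k$ we have $\delta<\rho$ and $\max\{|u|,|v|\}>k$. Cover $\{\delta<\rho\}$ by balls $B_{2\rho}(x)\subset B_2$, $x\in E$, with bounded overlap. Lemmas~\ref{level} and~\ref{energy}, applied to $u$ and $v$, give
\begin{equation}\label{H2}
\int_0^1\!\!\int_{H_2(t)}w\,dx\,dt\le C\sum_{l\ge0}(2^lK)^{-\beta}\le CK^{-\beta}.
\end{equation}

We require $\kappa\le\frac18$. By \eqref{mass} and Lemma~\ref{energy}, there is $t_1\in(0,1)$ such that
\[
\int w_+(t)\,\xi^q\,dx\ge\int\xi^q\,d\sigma_+-\frac14\qquad\text{for }t<t_1 .
\]
Take $\eps=\frac1{8M}$. Then fix $K$ so large that the last term of \eqref{H1} is at most $\frac18$ and the right hand side of \eqref{H2} is at most $t_1/64$. As $\sigma_+(E)\ge1$, subtraction shows that
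\[
\int_{B_2\cap\{0<w(t)\le K\}}w(t)\,dx\ge\frac38
\]
for $t<t_1$ outside a set of measure $t_1/8$. The same holds for $-w$. Hence there are $c>0$ and a set $I\subset(t_1/2,t_1)$ with $|I|\ge t_1/4$ such that
\begin{equation}\label{two}
|B_2\cap\{w(t)>c\}|\ge c,\qquad|B_2\cap\{w(t)<-c\}|\ge c\qquad(t\in I).
\end{equation}

\emph{Step 2: the cost of changing sign.} Let $\chi(w)$ be $0$ for $w\le2^{-N}\kappa$, $1$ for $w\ge\kappa$, and affine in $\log w$ in between. Let $\psi(S)$ vanish outside $(\kappa,2/\kappa)$ and equal $1$ on $[\sqrt\kappa,1/\kappa]$. We take $\psi$ affine in $\log S$ on $[\kappa,\sqrt\kappa]$ and affine on $[1/\kappa,2/\kappa]$.

For $\kappa\le h\le1$, estimate \eqref{low} gives $\int_0^1\int_{B_2\cap\{S<h\}}D^p\le Ch^p$. Summing over dyadic $h$, and using Lemma~\ref{energy} for $S\ge1/\kappa$, we find
\begin{equation}\label{psi}
\int_0^1\!\!\int_{B_2}|\n\psi(S)|^p\le C\big(|\log\kappa|^{1-p}+\kappa^{p-1}\big).
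\end{equation}
Let $\kappa$ be so small that $\kappa\le t_1/2$, $\sqrt\kappa\le c/2$, and $|B_2\cap\{S(t)>1/\kappa\}|\le c/2$ for $t<1$. By \eqref{two}, for $t\in I$ the product $\chi(w)\psi(S)$ takes each of the values $0$ and $1$ on a subset of $B_2$ of measure at least $c/2$. The Poincar\'e inequality gives $\int_I\int_{B_2}|\n(\chi\psi)|\ge c'>0$, with $c'$ independent of $\kappa$ and $N$. In view of \eqref{psi}, we can fix $\kappa$ so that $\int_I\int_{B_2}\psi|\n\chi|\ge c'/2$. By \eqref{alg},
\[
\frac{c'}2\le\frac\g N\Big(\int_\kappa^1\!\!\int_{B_2\cap\{S>\kappa,\ 2^{-N}\kappa<w<\kappa\}}\frac\E{w^2}\Big)^{1/2}\Big(\int_0^1\!\!\int_{B_2\cap\{S<2/\kappa\}}D^{2-p}\Big)^{1/2}.
\]
The last factor is bounded by Lemma~\ref{energy}, since $2-p<p$. \qed

\subsection{Selection of the scales}

Let $Z$ be the set of all $x$ such that $\limsup_{r\to0}r^{-d}\m(B_r(x))=\infty$ for every $d>d_*$. It is empty if $d_*<0$. Otherwise its Hausdorff dimension is at most $d_*$, by the Vitali covering lemma.

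Suppose that $\sigma(\R^n\setminus Z)>0$. Then there are numbers $d_*<d<d'\le n$ and a compact set $F\subset\operatorname{supp}\m$ such that
\begin{equation}\label{morrey}
\sigma(F)>0,\qquad\m(B_r(x))\le Cr^{d'}\quad(x\in F,\ r\le1).
\end{equation}
Fix a ball $B_R$ containing the $10$-neighbourhood of $F$. From now on constants may depend on $u,v,F,d,d'$, but not on the parameters $J,N,t_0$ introduced below.

For $j\ge0$ and $x\in F$ put
\[
r_j=2^{-j},\qquad a_j(x)=\log_2\big(r_j^{-d}\m(B_{r_j}(x))\big),\qquad F_j=\{x\in F:\ a_i(x)\le a_j(x)\text{ for all }i\ge j\}.
\]
We claim that, for some $c_0>0$ and all large $J$,
\begin{equation}\label{pliss}
\sum_{j<J}\sigma(F_j)\ge c_0J .
\end{equation}
Indeed, let $\bar a_j=\max_{i\ge j}a_i$. Then $\bar a_j-\bar a_{j+1}\le\mathbf 1_{F_j}(a_j-a_{j+1})$. On $F$ we have $\bar a_0\ge-C$ and, by \eqref{morrey}, $\bar a_J\le C-(d'-d)J$. Hence
\begin{equation}\label{sum}
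\sum_{j<J}\mathbf 1_{F_j}(a_j-a_{j+1})\ge(d'-d)J-C .
\end{equation}
If $Q$ is a cube of diameter $r/2$ and $x\in Q$, then $\m(B_r(x))\ge\m(Q)$. Summing over a grid of such cubes, we get
\[
\int_F\frac{\m(B_{2r}(x))}{\m(B_r(x))}\,d\m(x)\le\g\,\m(B_R)\qquad(r\le1).
\]
So $\int_F(a_j-a_{j+1})^2d\sigma\le C$. Integrating \eqref{sum} against $\sigma$ and applying the Schwarz inequality gives \eqref{pliss}.

For each $j$, partition $\R^n$ into a grid of cubes of diameter $r_j/2$. For a cube $Q$ of this grid with $s_Q:=\sigma(F_j\cap Q)>0$, pick $x_Q\in F_j\cap Q$ and set
\[
k_Q=s_Qr_j^{-n},\qquad\tau_Q=k_Q^{2-p}r_j^p .
\]
Given $M$, let $\kappa$ be the constant of Lemma~\ref{main} corresponding to $2^{|d|}M$. Given also $t_0<\min\{1,T\}$, call $Q$ \emph{good} if
\[
\m(B_{9r_j}(x_Q))+r_j^n\le Ms_Q,\qquad\lambda(B_{4r_j}(x_Q)\times(0,t_0))\le\kappa s_Q .
\]
By bounded overlap, the sum of $s_Q$ over the remaining cubes of one generation is at most $C/M+C\kappa^{-1}\lambda(B_R\times(0,t_0))$. We fix $M$ so that this is at most $c_0/2$ for all small $t_0$. By \eqref{morrey}, $\tau_Q\le Cr_j^{(2-p)(d'-d_*)}$, so $\tau_Q\le t_0$ for $j\ge j_0(t_0)$. Let $\mathcal G$ be the family of good cubes of generations $j_0\le j<J$. For large $J$, \eqref{pliss} gives
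\begin{equation}\label{good}
\sum_{Q\in\mathcal G}s_Q\ge c_0J/4 .
\end{equation}

\subsection{Completion of the proof}

Let $Q\in\mathcal G$ be of generation $j$. Replace $u(x,t)$ by $k_Q^{-1}u(x_Q+r_jx,\tau_Qt)$, and similarly for $v$. This preserves the form of \eqref{eq} and the constants $c_1,c_2$, and it divides the masses of $\m,\sigma,\lambda$ by $s_Q$. For $x\in F_j\cap Q$ and $\rho\le r_j$, the definition of $F_j$ gives
\[
\m(B_\rho(x))\le2^{|d|}M(\rho/r_j)^ds_Q .
\]
As the balls are open, this bound extends to the closure of $F_j\cap Q$. So Lemma~\ref{main} applies, with $E$ the rescaled closure. In the original variables it states that
\begin{equation}\label{cube}
N^2s_Q\le Ck_Q\int_{\kappa\tau_Q}^{\tau_Q}\int_{B_{2r_j}(x_Q)\cap\{S>\kappa k_Q,\ 2^{-N}\kappa k_Q<w<\kappa k_Q\}}\frac\E{w^2}.
\end{equation}

Group the cubes according to the power $k$ of $2$ for which $k\le k_Q<2k$. Since $M^{-1}\le k_Q\le C2^{nJ}$, there are at most $CJ$ groups. Within a group, $\tau_Q$ is comparable to $k^{2-p}r_j^p$, so the cylinders in \eqref{cube} have bounded overlap. Apply Lemma~\ref{upper} with $\kappa k$ in place of $k$, and with $h=2^{1-i}\kappa k$, $i=0,\dots,N$. We obtain
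\[
N^2\sum_{k\le k_Q<2k}s_Q\le Ck\int_0^{t_0}\!\!\int_{B_R\cap\{S>\kappa k,\ 2^{-N}\kappa k<w<2\kappa k\}}\frac\E{w^2}\le C\big(N+2^N\omega(t_0)\big).
\]
Summing over the groups and using \eqref{good}, we arrive at $N^2\le C(N+2^N\omega(t_0))$. Letting first $t_0\to0$ and then $N\to\infty$ gives a contradiction. Hence $\sigma$ is concentrated on $Z$. \qed

\section{Proof of Theorem~\ref{T2}}

Now $0\le d_*<n-1$. We write $f\approx g$ if $f/g$ lies between positive constants depending only on $n$ and $p$. We first build a solution whose mass, at a small time, is spread over very many generations of a Cantor set. We then show that this mass can be redistributed among the generations without changing the trace.

Here and in Section~5 we use a standard compactness fact. Bounded weak solutions of \eqref{eq} obey interior H\"older estimates depending only on the data and the bound \cite[Chapter~IV]{DiB}. So a locally uniformly bounded sequence of them has a locally uniformly convergent subsequence. By \eqref{chain} with $\Phi(z)=z^2$, the gradients converge in $L^p_{\rm loc}$, and the limit is a weak solution.

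\subsection{Construction of the Cantor set}

By a \emph{cell with $N$ holes} we mean an open ball with $N$ disjoint closed balls of equal radii removed from its interior. For a function $\psi$ on a cell, $\psi_{\rm in}$ and $\psi_{\rm out}$ denote its mean values over the inner and outer boundaries.

\begin{lemma}\label{cell}
Let $\Omega$ be a cell with $N=2^l$ holes, $l\ge0$. There are a Lipschitz function $f:\overline\Omega\to[0,1]$, equal to $0$ on the outer boundary and to $1$ on the inner boundary, and a bounded vector field $J$, such that $J\cdot\n f=|\Omega|^{-1}$ a.e.\ and
\begin{equation}\label{flux}
\int_\Omega J\cdot\n\psi\,dx=\psi_{\rm in}-\psi_{\rm out}\quad\text{for all Lipschitz }\psi .
\end{equation}
\end{lemma}

\proof Put $g=J\cdot\n f$. An orientation preserving diffeomorphism $\Theta$ transforms $f,J,g$ into
\begin{equation}\label{push}
f\circ\Theta^{-1},\qquad\frac{D\Theta\,J}{\det D\Theta}\circ\Theta^{-1},\qquad\frac g{\det D\Theta}\circ\Theta^{-1}.
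\end{equation}
It preserves \eqref{flux} if it is a homothety on each boundary sphere. By the theorem of Dacorogna and Moser \cite{DM}, every smooth positive function of mean value $1$ on $\overline\Omega$ is the Jacobian of a diffeomorphism of $\overline\Omega$ fixing the boundary. Since \eqref{flux} forces $\int g=1$, it suffices to find $f,J$ for which $g$ is smooth and positive.

Any two cells with $N$ holes are related by a diffeomorphism of the above kind: shrink the holes, move them, and enlarge them again. So one cell for each $N$ is enough. For $N=1$ take $f$ and $J$ radial. Once the lemma is known for $N=2$, it follows for $N=2^l$. Indeed, insert scaled copies of the two-hole cell into the holes, halving the flux each time, and make the increment of $f$ across each of the $l$ layers proportional to the volume of that layer.

Let $N=2$. Put $h(x)=\frac12\Gamma(x-e_1)+\frac12\Gamma(x+e_1)$, where $\Gamma$ is the fundamental solution of $-\Delta$. The only critical point of $h$ is the origin, and it is nondegenerate. Let $h_0$ denote the leading part of $h$ at each of the points $\pm e_1$, $0$, $\infty$. Thus $h_0$ is radial about $\pm e_1$, $h_0=\Gamma$ at infinity, and $h_0=h(0)+\Pi$ at the origin, where $\Pi$ is a harmonic quadratic form.

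Take a small annulus around each of the three finite points, and a large annulus for $\infty$. After rescaling, $h-h_0$ and its derivatives are arbitrarily small there compared with $|\n h_0|$. The field $\n(h-h_0)$ has zero divergence and zero flux, so it is the divergence of a correspondingly small antisymmetric matrix field. Cutting off this matrix field and the function $h-h_0$, we obtain $f$ and $J$, smooth off $\pm e_1$, with $\dv J=0$ and with $J\cdot\n f>0$ except at $0$. Near $\pm e_1$, $0$ and $\infty$ they coincide with $h_0$ and $\n h_0$.

It remains to remove the zero of $g$ at the origin. Put $r=|x|$ and $s=\frac n{n-1}\in(1,2]$. Near $0$ replace $\Pi$ by $\varpi(r)\Pi$. Here $\varpi>0$ is smooth for $r>0$, is a multiple of $r^{s-2}$ for small $r$, equals $1$ outside a small ball, and satisfies $-1\le r\varpi'/\varpi\le0$. Since $2|\Pi|\le r|\n\Pi|$,
\[
\n\Pi\cdot\n(\varpi\Pi)=\varpi|\n\Pi|^2+2\varpi'\Pi^2/r\ge\tfrac12\varpi|\n\Pi|^2 .
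\]
Thus $g>0$ off the origin, and $g=r^sG(x/r)$ near it, with $G$ smooth and positive.

Let $\Theta(x)=\eps\,G(x/r)^{1/n}r^{s-1}x$ near $0$, with $\eps$ small. Extend $\Theta$ smoothly and increasingly along rays so that it is the identity outside a small ball. Near $0$ we have $\det D\Theta=s\eps^nr^sG$. Hence, after the transformation \eqref{push}, $g$ is constant near $0$, $f-h(0)$ is homogeneous of degree one there, and $J$ is homogeneous of degree zero. So $f$ is Lipschitz near $0$, and $J$ is bounded and therefore divergence free across $0$. Finally, restrict $f$ and $J$ to the cell between a low and a high level of $f$, and normalize $f$. \qed

\medskip
Since $d_*<n$, we can fix $\rho\in(0,1)$ and $N=2^l$ such that $N\rho^{d_*}>1$ and $B_1$ contains $N$ disjoint closed balls of radius $\rho$. Start from $\overline{B_1}$. In each of the $N_j$ balls of generation $j$, which have radius $\rho^j$, place a scaled copy of this configuration if $N_j<\rho^{-jd_*}(1+j)^{1/(2-p)}$. Otherwise place one concentric ball of radius $\rho^{j+1}$. The threshold increases with $j$, and its consecutive ratios tend to $\rho^{-d_*}<N$. Hence
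\begin{equation}\label{Nj}
N_j\approx\rho^{-jd_*}(1+j)^{\frac1{2-p}} .
\end{equation}
Let $\K$ be the limit set, and let $\mu$ give mass $1/N_j$ to each ball of generation $j$. By \eqref{Nj}, $\mu(B_r(x))\le\g r^{d_*}$ and $\K$ has Hausdorff dimension $d_*$.

Let $V_j=N_j\rho^{jn}|B_1|$. On each cell between generations $j$ and $j+1$, take the scaled copy of the pair from Lemma~\ref{cell}. Put $y=V_j-(V_j-V_{j+1})f$, and multiply the field by $-1/N_j$. Outside $B_1$ put $y=|B_1||x|^n$ and $J=x/(ny)$. Set $y=0$ on $\K$. Then $y$ is continuous, it is locally Lipschitz off $\K$, and
\begin{equation}\label{Jy}
\dv J=0,\qquad J\cdot\n y=1\qquad\text{in }\R^n\setminus\K .
\end{equation}
The total flux of $J$ is $1$, so \eqref{Jy} gives $\int_{\R^n}\phi(y(x))\,dx=\int_0^\infty\phi(y)\,dy$.

On the cells of generation $j$ we have $y\approx V_j$, $|\n y|\le\g V_j\rho^{-j}$ and $|J|\le\g\rho^j/V_j$. By \eqref{Nj}, $V_j^{2-p}\approx\rho^{jp}(1+j)$. Together with \eqref{Jy}, this shows that
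\begin{equation}\label{P}
|\n y|\approx\frac1{|J|}\approx P(y),\qquad P(y)^p=\begin{cases}y^{2(p-1)}\log(e/y),&y\le1,\\ y^{p-p/n},&y\ge1.\end{cases}
\end{equation}

\subsection{Construction of the first solution and of the equation}

Choose a smooth $Z$ on $(0,\infty)$ with $Z>0$, $Z'<0$, $Z''>0$, and $Z(y)=\log(1/y)$ for small $y$. For large $y$ let $Z$ be a small positive multiple of
\[
1+y^{-\frac{(2-p)d_*}{n(p-1)}}\quad\text{if }d_*>0,\qquad(\log y)^{-\frac{p-1}{2-p}}\quad\text{if }d_*=0 .
\]
Direct differentiation gives
\begin{equation}\label{Z}
P^p(Z'')^{p-1}\approx Z\quad\text{on }(0,\infty).
\end{equation}

Let $T$ be small and $0<t\le T$. Put $a=\frac1{p-1}>1$ and $\tau=t^{1/(2-p)}$. Define the large number $\ell=\ell(t)$ by
\[
\frac1\tau=\ell+1+I(\ell),\qquad I(\ell)=\frac12\int_0^\infty e^{-as}(1+s/\ell)^{-a}\,ds .
\]
The function $I$ is bounded and $I'=O(\ell^{-2})$, so $\tau\ell\approx1$ and $-\ell'\approx\ell/t$. With $y_0=e^{-\ell}$ and $\Lambda=\frac12\tau\ell^ae^{a\ell}$, set
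\[
U(y,t)=\begin{cases}-\tau Z'(y),&y\ge y_0,\\[2pt]
\tau e^\ell+\Lambda\displaystyle\int_y^{y_0}z^{a-2}\log^{-a}(1/z)\,dz,&0\le y\le y_0,\end{cases}
\qquad H(y,t)=\int_0^yU(z,t)\,dz .
\]
The function $U$ is positive, continuous, decreasing in $y$, and locally Lipschitz in $t$. We have $H(y_0,t)=\tau(1+I(\ell))=1-\tau\ell$, and therefore
\begin{equation}\label{H}
H(y,t)=1-\tau Z(y)\qquad(y\ge y_0).
\end{equation}

We claim that
\begin{equation}\label{struct}
-H_t\approx P(y)^p|U_y|^{p-1}.
\end{equation}
For $y>y_0$ this follows from \eqref{H}, \eqref{Z} and $\tau'\approx\tau^{p-1}$. For $y<y_0$, regard $U$ as a function of $y$ and $\ell$. As $\ell\to\infty$,
\[
\partial_\ell U=\big(\tfrac12+o(1)\big)\tau e^\ell+\big(a+o(1)\big)\Lambda\int_y^{y_0}z^{a-2}\log^{-a}(1/z)\,dz\approx\tau e^\ell .
\]
Thus $-U_t\approx e^\ell/t$ and $-H_t\approx ye^\ell/t$. On the other hand, $P^p|U_y|^{p-1}\approx\Lambda^{p-1}y\approx\tau^{p-2}e^\ell y=ye^\ell/t$. This proves \eqref{struct}.

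Define
\[
u(x,t)=U(y(x),t),\qquad F(x,t)=H_t(y(x),t)\,J(x).
\]
By \eqref{Jy}, \eqref{P} and \eqref{struct}, almost everywhere
\begin{equation}\label{Fu}
\n u\ne0,\qquad|F|\approx|\n u|^{p-1},\qquad F\cdot\n u\approx|\n u|^p .
\end{equation}
For $t$ away from $0$ we have $|F|\le Cy/P(y)$ near $\K$, which is bounded. So $u$, being the locally uniform limit of $U(\max\{y,\delta\},t)$ as $\delta\to0$, is locally Lipschitz in $\R^n\times(0,T]$.

By \eqref{Jy}, $\dv F=u_t$ off $\K$. The identity holds across $\K$ as well, since cutting off a test function by a function of $y$ rising from $0$ to $1$ on $(\delta,2\delta)$ produces an error $O(\delta)$.

The mass $H(\infty,t)$ of $u(t)$ tends to $1$ as $t\to0$. For fixed $j$ and small $t$, the mass outside the balls of generation $j$ is at most $\tau Z(V_j)$, and the rest is shared equally among these balls. Hence $u(t)\to\mu$.

We now define the equation. Put $\mathbf e=\n u/|\n u|$, $\mathbf f=F/|\n u|^{p-1}$ and
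\[
\mathsf M=\frac{\mathbf f\otimes\mathbf f}{\mathbf f\cdot\mathbf e}+\mathrm{Id}-\mathbf e\otimes\mathbf e .
\]
By \eqref{Fu}, this symmetric matrix is bounded and uniformly positive definite, and $\mathsf M\mathbf e=\mathbf f$. Let $\phi(s)=(2s)^{p-2}$ for $s\le\frac12$, $\phi(s)=1$ for $\frac12\le s\le2$, and $\phi(s)=(s/2)^{p-2}$ for $s\ge2$. Set
\[
\A(x,t,\xi)=|\n u|^{p-2}\,\phi\Big(\frac{|\mathsf M^{1/2}\xi|}{|\mathsf M^{1/2}\n u|}\Big)\mathsf M\xi .
\]
Since $\phi(s)\approx(s\phi(s))'\approx s^{p-2}$, the matrix $D_\xi\A$ is symmetric with eigenvalues $\approx|\xi|^{p-2}$. Integration along segments gives \eqref{s1} and \eqref{s2}. Moreover,
\begin{equation}\label{lin}
\A(x,t,r\n u)=rF\qquad\text{for }\tfrac12\le r\le2 .
\end{equation}
In particular, $\frac12u$, $u$ and $\frac32u$ all solve \eqref{eq}.

\subsection{Construction of the other solutions}

Fix a nonzero $\chi_0\in C_0^\infty(\frac14,\frac34)$ with $|\chi_0|\le1$ and $\int\chi_0=0$. Put $\chi(x,t)=\chi_0(H(y(x),t))$. Since $H_y=U$,
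\begin{equation}\label{chi}
u\chi_t=F\cdot\n\chi,\qquad\int u\chi\,dx=0,\qquad\int u\chi^2\,dx=\|\chi_0\|_2^2 .
\end{equation}
For small $T$, on the support of $\chi$ we have $y>y_0$ and $\frac1{4\tau}\le\log\frac1y\le\frac3{4\tau}$. There $U=\tau/y$ and $|H_t|\approx1/t$. By \eqref{P} and \eqref{struct},
\[
u|\n u|^{p-2}|\n\chi|^2\le C\,\frac{U^3|H_t|}{|U_y|}\le C\,\frac{\tau^2}{ty}.
\]
Integrating over this range of $y$, and then in time, we obtain
\begin{equation}\label{small}
\int_0^t\!\!\int u|\n u|^{p-2}|\n\chi|^2\le C\tau(t).
\end{equation}

Let $|\vartheta|\le\frac12$ and $0<s<T$. Let $v=v_s$ be the weak solution of \eqref{eq} in $B_{1/s}\times(s,T)$ with $v=u$ on the lateral boundary and $v(s)=(1+\vartheta\chi(s))u(s)$. It exists by the theory of monotone operators \cite{Li}. By the comparison principle, $r=v/u$ takes values in $[\frac12,\frac32]$. In view of \eqref{lin},
\[
G:=\A(\n v)-rF=\A(r\n u+u\n r)-\A(r\n u).
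\]
Since $p<2$, conditions \eqref{s1} and \eqref{s2} give
\[
|G|^2\le\g\,u|\n u|^{p-2}\,G\cdot\n r .
\]
Use \eqref{chain2} with $\Psi=(v-u)^2/u$. No cut-off is needed, because $\Psi_u=1-r^2$ and $\Psi_v=2(r-1)$ vanish on the lateral boundary. We get $2\iint G\cdot\n r\le\vartheta^2\|\chi_0\|_2^2\le1$. By \eqref{chi},
\[
\frac d{dt}\int v\chi\,dx=-\int\A(\n v)\cdot\n\chi\,dx+\int ru\chi_t\,dx=-\int G\cdot\n\chi\,dx .
\]
The Schwarz inequality and \eqref{small} now yield
\begin{equation}\label{moment}
\Big|\int v_s(t)\chi(t)\,dx-\vartheta\|\chi_0\|_2^2\Big|\le C\tau(t)^{1/2}\qquad(s<t<T),
\end{equation}
with $C$ independent of $s$.

Along a sequence $s\to0$, the functions $v_s$ converge locally uniformly to a solution $v^\vartheta$ with $\frac12u\le v^\vartheta\le\frac32u$. The datum $(1+\vartheta\chi(s))u(s)$ is a function of $y$, has the same mass as $u(s)$, and is at most $\frac32u(s)$. So it too converges to $\mu$. By Lemma~\ref{energy}, for each $\var\in C_0^\infty(\R^n)$ and small $s$,
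\[
\Big|\int(v_s(t)-v_s(s))\var\,dx\Big|\le C(\var)\,t^{1/p}.
\]
Hence every $v^\vartheta$ has trace $\mu$. Finally, \eqref{moment} gives
\[
\lim_{t\to0}\int v^\vartheta(t)\chi(t)\,dx=\vartheta\|\chi_0\|_2^2 .
\]
So the solutions $v^\vartheta$, $|\vartheta|\le\frac12$, are all different. \qed

\section{Example of application}

Lemma~\ref{level} also yields existence. Together with Theorem~\ref{T1}, it gives unique solvability for a large class of singular data, for every $p\in(1,2)$.

\begin{proposition}
Let $\mu$ be a compactly supported signed measure such that $|\mu|(B_r(x))\le Mr^d$ for all $x$ and $r\le1$, where $d_*<d\le n$. Then \eqref{eq} has exactly one solution with trace $\mu$ and absolute trace $|\mu|$. It is nonnegative if $\mu\ge0$.
\end{proposition}

\proof The measure $|\mu|$ vanishes on sets of dimension less than $d$. So uniqueness and the last assertion follow from Corollary~\ref{cor}.

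Let $u_i$ be the bounded finite energy solutions of the Cauchy problem whose initial data are mollifications of $\mu$. Put $Y(k,t)=\int(|u_i(t)|-k)_+dx$. Testing with truncations shows that $Y$ is nonincreasing in $t$, that $Y\le|\mu|(\R^n)$, and that
\[
\int_s^T\!\!\int_{\{k/2<|u_i|<k\}}|\n u_i|^p\le\g k\,Y(k/2,s).
\]
The mollified data satisfy the same Morrey bound, so Lemma~\ref{level} applies at every centre. Use it on coverings of $\R^n$ with bounded overlap, at the levels $2^lk$, $l\ge0$. Since $Y(k,t)\le\sum_l2^lk\,|\{|u_i(t)|>2^lk\}|$, we get
\[
(t-s)\,Y(k,t)\le Ck^{-\beta}\,Y(k/2,s)\qquad(k\ge k_0,\ \ 0<s<t<\min\{1,T\}).
\]
After $l$ iterations, $Y(k,t)\le C(l,t)k^{-l\beta}$ for large $k$. Thus $u_i(t)$ is bounded in every $L^r(\R^n)$, $1\le r<\infty$, uniformly in $i$ and for $t$ away from $0$.

For $r\ge2$ with $rp>n(2-p)$, the interior supremum of a bounded weak solution is controlled by its local $L^r$ norm (see \cite[Chapter~V]{DiB}, \cite[Appendix~A]{DGV}). So the $u_i$ are locally uniformly bounded, and a subsequence converges to a solution $u$. By Lemma~\ref{energy} and \eqref{abs}, for $0\le\var\in C_0^\infty(\R^n)$ and small $t$,
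\[
\Big|\int u(t)\var\,dx-\int\var\,d\mu\Big|\le Ct^{1/p},\qquad\int|u(t)|\var\,dx\le\int\var\,d|\mu|+Ct^{1/p}.
\]
Hence $u$ has the required traces. \qed

\end{document}
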